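# Superrigidity for smooth actions of lattices with a higher-rank non-archimedean factor

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a form of Margulis superrigidity with target Diff^∞(M), where M is a closed manifold of any dimension and no invariant measure is assumed. Every smooth action of a cocompact lattice in a higher-rank simple group over a non-archimedean local field preserves a smooth Riemannian metric. In positive characteristic the action has finite image. For n ≥ 3 we also describe all smooth actions of SL_n(ℤ[1/N]), and we show that every smooth action of SL_n(ℚ) extends to SL_n(ℝ).

## 1. Introduction

Throughout, $M$ is a closed connected manifold of arbitrary dimension $d$, and $\mathrm{Diff}(M)$ is its group of $C^\infty$ diffeomorphisms with the $C^\infty$ topology. The field $k$ is a non-archimedean local field of any characteristic. We write $H=\mathbf H(k)$, where $\mathbf H$ is simply connected, almost $k$-simple and of $k$-rank at least $2$.

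**Theorem 1.** *Let $L$ be a compactly generated, second countable, locally compact group, possibly trivial. Let $\Gamma<H\times L$ be a lattice that is either cocompact, or finitely generated, virtually torsion-free and undistorted. For a compact set $W\subset L$ put*
$$\Gamma_W=\{\gamma=(\gamma_H,\gamma_L)\in\Gamma:\gamma_L\in W\}.$$
*Then for every homomorphism $\alpha:\Gamma\to\mathrm{Diff}(M)$, the set $\alpha(\Gamma_W)$ is relatively compact.*

It follows that the closure $\overline\Gamma$ of $\{(\gamma_L,\alpha(\gamma))\}$ in $L\times\mathrm{Diff}(M)$ is locally compact and maps properly to $L$. So $\alpha$ comes from a continuous action of a compact extension of the closure of the projection of $\Gamma$ to $L$. By [LMR], the theorem applies to irreducible $S$-arithmetic lattices over number fields that have a factor $H$ as above.

**Corollary 2.** *Let $G$ be a finite product of groups $\mathbf G_i(k_i)$, where each $k_i$ is a non-archimedean local field and each $\mathbf G_i$ is connected semisimple with all almost $k_i$-simple factors of rank at least $2$. Let $\Gamma<G$ be a cocompact lattice. Then every smooth action of $\Gamma$ on $M$ preserves a smooth Riemannian metric. If all $k_i$ have positive characteristic, the action has finite image.*

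In characteristic zero every lattice in $G$ is cocompact. A torsion-free cocompact lattice in $\mathrm{SL}_3(\mathbb F_p((t)))$ is therefore an infinite, finitely presented, torsion-free group all of whose smooth actions on closed manifolds have finite image.

**Corollary 3.** *Let $n\ge3$, and let $\widetilde G$ be the universal (double) cover of $\mathrm{SL}_n(\mathbb R)$.*

*(a) Let $\Gamma=\mathrm{SL}_n(\mathbb Z[1/N])$ with $N\ge2$, and let $\widetilde\Gamma$ be its preimage in $\widetilde G$. Every homomorphism $\alpha:\Gamma\to\mathrm{Diff}(M)$ has the form $\alpha(\gamma)=\rho(\tilde\gamma)\kappa(\tilde\gamma)$. Here $\rho$ is a smooth action of $\widetilde G$, and $\kappa$ is an action of $\widetilde\Gamma$ that has finite image and commutes with $\rho$.*

*(b) Every homomorphism $\mathrm{SL}_n(\mathbb Q)\to\mathrm{Diff}(M)$ extends to a smooth action of $\mathrm{SL}_n(\mathbb R)$.*

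### Previous results

Brown, Fisher and Hurtado [BFH1, BFH2] proved Zimmer's conjecture on low-dimensional actions for cocompact lattices in $\mathrm{SL}_n(\mathbb R)$ and for $\mathrm{SL}_n(\mathbb Z)$. For the groups considered here, the best results I know are the following.

* Gonen Cohen [GC1] proved that $C^1$ actions of higher-rank $p$-adic lattices are finite when $\dim M$ is less than the rank.
* Lee and Miller [LM, Theorems 1.4 and 1.8] proved Zimmer's conjecture that smooth *measure-preserving* actions of higher-rank $p$-adic lattices are isometric in every dimension. Their method starts from an invariant probability measure.
* Gonen Cohen [GC2] conjectured that $C^1$ actions of $\mathbf G(\mathbb Q)$ virtually extend to $\mathbf G(\mathbb R)$, for $\mathbf G$ simply connected and absolutely almost simple. He showed that this fails for actions by homeomorphisms. The positive results recorded there are in low dimensions.

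Corollary 2 needs neither a dimension bound nor an invariant measure, and it includes positive characteristic. Theorem 1 also covers lattices with real factors, which do have non-isometric actions. Corollary 3(b) proves the conjecture of [GC2] for $C^\infty$ actions of $\mathrm{SL}_n(\mathbb Q)$, $n\geq3$, in all dimensions. Our proof uses jets of arbitrarily high order and does not address $C^1$ actions.

### Method

We use the scheme of [BFH2]. First one proves subexponential growth of derivatives for typical elements, by averaging measures on the suspension. Then one factors an arbitrary element into controlled pieces. Finally one applies strong property (T).

In [BFH2] the dimension bound enters when extra invariance is deduced from non-resonance [BRHW], and again in the use of cocycle superrigidity. Sections 4 and 5 replace both steps. A version of Margulis's centralizer argument shows that the jets of one root group grow subexponentially, because real representations of $k$ have open kernel. That root group still shears the base polynomially. A shearing argument in the style of Ratner [Ra] then passes invariance and slow growth to the neighbouring roots.

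## 2. Standard facts

Let $\mathcal O$ be the ring of integers of $k$, $\varpi$ a uniformizer, and $q=|\varpi|^{-1}$ the size of the residue field. Let $|g|$ denote word length in $H$ for a compact generating set. Fix a maximal split torus $\mathbf S$. Let $A\cong\mathbb Z^{\operatorname{rank}}$ be the group of values at $\varpi$ of its cocharacters, with a Euclidean norm $\|\cdot\|$.

**(H1)** $H=C_0AC_0$ for a compact set $C_0$, and $\|a\|$ is comparable to $|a|$ for large $a\in A$. The Weyl group acts irreducibly on $A\otimes\mathbb R$. There is a $k$-homomorphism with finite central kernel from $\mathrm{SL}_3$ or $\mathrm{Sp}_4$ to $\mathbf H$ taking the diagonal torus into $\mathbf S$. See [Mar, Chapter I].

**(H2)** $H$ has property (T) [Mar, Chapter III]. Every proper open subgroup of $H$ is compact [Pr].

**(H3)** For $b\in A$ let $V_b=\{g:b^{-j}gb^j\to1\text{ as }j\to+\infty\}$. Its roots are those $\chi$ with $|\chi(b)|>1$. Call a compact open subgroup $K$ *good* if, for each $b\in A$, it is a product $K=K_b^-K_b^+$ of closed subgroups such that:

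* $K_b^+=K\cap V_b$ and $bK_b^-b^{-1}\subset K_b^-$;
* $a^{-1}K_b^+a\subset K_b^+$ whenever $a\in A$ satisfies $|\chi(a)|\ge1$ for all roots $\chi$ of $V_b$.

There are arbitrarily small good subgroups, for example Moy–Prasad subgroups of positive depth [MP].

**(H4)** (de la Salle's property $(*)$ [dlS], extending work of Lafforgue and Liao.) There are $s_0,t_0>0$ and probability measures $\zeta_n$ supported in $\{|g|\le n\}$ with the following property. Let $\pi_i:H\to B(X_i,X_{i+1})$, $i=0,1$, be strongly continuous, where $X_0,X_2$ are Banach spaces and $X_1$ is a Hilbert space. Suppose that $\pi(gg'):=\pi_1(g)\pi_0(g')$ depends only on $gg'$, and that $\|\pi_i(g)\|=O(e^{s_0|g|})$. Then there is an operator $P$ with $\|\pi(\zeta_n)-P\|=O(e^{-t_0n})$ and $\pi(\delta_g*\zeta_n)\to P$ for every $g$.

**Jets.** Fix a Riemannian metric $\mathsf g$ on $M$. For $r\ge1$, let $J^r_w$ be the space of $r$-jets at $w$ of functions vanishing at $w$. Give this bundle a smooth metric, dual to $\mathsf g$ when $r=1$. A diffeomorphism $f$ induces a linear map $J^r_wf:J^r_w\to J^r_{f(w)}$. Put
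$$\ell_r(f,w)=\log\max\{\|J^r_wf\|,\|(J^r_wf)^{-1}\|\},\qquad \ell_r(f)=\max_w\ell_r(f,w).$$
These quantities are nonnegative and subadditive under composition. The maps $f^{\pm1}$ are $e^{\ell_1(f)}$-Lipschitz. In exponential charts of a fixed small radius, the derivatives of $f$ at $w$ of orders $1,\dots,r$ are $O_r(e^{\ell_r(f,w)})$.

## 3. Mean growth of cocycles

Sections 3–5 prove the following theorem.

**Theorem 4.** *Let $H$ have a Borel measure-preserving action on a standard probability space $(Y,m)$. Let $c:H\times Y\to\mathrm{Diff}(M)$ be a Borel cocycle with countably many values. Assume that:*

* *some compact open subgroup $K$ acts freely on $Y$, and $c(g,y)=\mathrm{id}$ for $g\in K$;*
* *$F^r_g(y):=\ell_r(c(g,y))$ is integrable for all $g$ and $r$.*

*Then for every $r$, $\|F^r_g\|_1=o(|g|)$ as $|g|\to\infty$.*

The function $g\mapsto\|F_g^r\|_1$ is symmetric, subadditive and $K$-bi-invariant. In particular it is bounded on compact sets.

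Let $H$ act on $X=Y\times M$ by $g(y,w)=(gy,c(g,y)w)$. For $x=(y,w)$ write $\ell_r(g,x)=\ell_r(c(g,y),w)$. As a Borel $K$-space, $Y\cong K\times Y_0$. Give $Y_0$ a compact metrizable topology inducing its Borel structure. Then $X$ is compact metrizable and $K$ acts continuously on it.

Let $\mathcal M$ be the compact convex set of probability measures on $X$ that project to $m$. Since $C(X)$ is dense in $L^1(Y;C(M))$, integration of any function in the latter space is continuous on $\mathcal M$. Hence each element of $H$ acts on $\mathcal M$ by an affine homeomorphism.

For $\mu\in\mathcal M$ and $g$ preserving $\mu$, put
$$I^r_\mu(g)=\int\ell_r(g,x)\,d\mu,\qquad \lambda^r_\mu(g)=\lim_n\frac{I^r_\mu(g^n)}n=\inf_n\frac{I^r_\mu(g^n)}n,\qquad\lambda_\mu=\lambda^1_\mu .$$
The function $I^r_\mu$ is symmetric and subadditive on the stabilizer of $\mu$. So $\lambda_\mu$ is homogeneous and subadditive on any abelian subgroup of that stabilizer.

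**Lemma 5.**

*(a) $\lambda_\mu(g)=0$ implies $\lambda^r_\mu(g)=0$ for all $r$.*

*(b) Let $\mu\in\mathcal M$ be invariant under an element $b$ and a subgroup $N$. Let $T$ be a solvable subgroup centralizing $b$ and normalizing $N$. Then some $\mu'\in\mathcal M$ is invariant under $b$, $N$ and $T$, and satisfies $\lambda_{\mu'}(b)\ge\lambda_\mu(b)$.*

*(c) If $\lambda_\mu(a)=0$ for every $a$-invariant $\mu\in\mathcal M$, then $\|F^r_{a^n}\|_1=o(n)$ for all $r$.*

*Proof.* (a) The number $\lambda^r_\mu(g)$ vanishes exactly when all Lyapunov exponents on $J^r$ vanish almost everywhere. The bundle $J^r$ has an invariant filtration with quotients $\mathrm{Sym}^iJ^1$, so its exponents are sums of exponents of $J^1$.

(b) The map $\nu\mapsto\lambda_\nu(b)$ is affine and upper semicontinuous on the $b$-invariant measures in $\mathcal M$. It is $T$-invariant, because for $g\in T$,
$$|\ell_1(b^n,gx)-\ell_1(b^n,x)|\le F^1_g(y)+F^1_g(b^ny).$$
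So the measures $\nu\in\mathcal M$ invariant under $b$ and $N$ with $\lambda_\nu(b)\ge\lambda_\mu(b)$ form a nonempty compact convex $T$-invariant set. The solvable group $T$ has a fixed point in it.

(c) Choose a Borel map $w_n(y)$ maximizing $\ell_r(c(a^n,y),\cdot)$, and let $\xi_n$ be the lift of $m$ to its graph. Put $\mu_n=\frac1n\sum_{j<n}a^j_*\xi_n$. Cut $[0,n)$ into blocks of length $R$ and average over the $R$ possible offsets. This gives
$$\frac1n\|F^r_{a^n}\|_1\le\frac1R\int\ell_r(a^R,x)\,d\mu_n+\frac{2R}n\|F^r_a\|_1 .$$
Pass to a subsequence realizing the upper limit of the left side, along which $\mu_n\to\mu$. Then $\mu$ is $a$-invariant, and that upper limit is at most $\inf_R I^r_\mu(a^R)/R=0$. ∎

Let $H_0=\mathrm{SL}_3(k)$ or $\mathrm{Sp}_4(k)$ act through the map in (H1), which we suppress from the notation. Let $A_0\cong\mathbb Z^2$ be the analogue of $A$ in $H_0$. In Sections 4 and 5, roots are roots of $H_0$. The root groups are $U_\chi=\{x_\chi(t):t\in k\}$, with $ax_\chi(t)a^{-1}=x_\chi(\chi(a)t)$. Fix $n_0\ge0$ such that $x_\chi(\varpi^{n_0}\mathcal O)\subset K$ for all $\chi$.

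We will use Mautner's lemma: if $\mu$ is $A_0U_\chi$-invariant and $b\in A_0$ has $\chi(b)\ne1$, then every $b$-invariant function in $L^2(\mu)$ is $U_\chi$-invariant.

## 4. Close pairs of points

Fix $a\in A_0$ and a root $\beta$ with $|\beta(a)|<1$. For $x=(y,w)$ write $a^jx=(a^jy,w_j)$. Since $c$ is trivial on $K$,
$$c(a^j,x_\beta(s)y)=c(a^j,y)\qquad(j\ge0,\ s\in\varpi^{n_0}\mathcal O).\tag{1}$$

**Lemma 6.** *Let $\mu\in\mathcal M$ be $a$-invariant, let $\mu(B)>0$, and let $i\in\mathbb Z$. There are $\theta,\eta>0$ such that, for every large $N$, some integer $n\in[N,2N]$ with $n\equiv i \pmod 2$ has the following property. Whenever $\mu(E)<\eta$, the set $B\setminus E$ contains points $x=(y,w)$ and $x'=(x_\beta(s)y,w')$ with*
$$|s|=q^{-n},\qquad \operatorname{dist}(w_j,w'_j)\le e^{-\theta N}\quad(0\le j\le N).$$

*Proof.* **Step 1: Lyapunov norms.** Put $p=\mu(B)/2$. Choose $\varepsilon\in(0,1/100)$ with $20\varepsilon d<\frac p2\log q$. Take it so small that the invariant set on which the fibre derivative of $a$ has no exponent in $(0,10\varepsilon]$ has measure greater than $1-p$.

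On this set, the Oseledets–Pesin reduction and tempering lemma [BP] give an invariant splitting $E^u\oplus E^{cs}$, norms $|v|_x=\max(|v^u|_x,|v^{cs}|_x)$, and a measurable function $\omega\geq1$. In these norms the derivative expands $E^u$ by at least $e^{9\varepsilon}$, and $E^{cs}$ by at most $e^\varepsilon$. Moreover
$$|v|\le|v|_x\le\omega(x)|v|,\qquad e^{F^1_a(y)+F^2_a(y)}\le\omega(x),\qquad\omega(a^{\pm1}x)\le e^\varepsilon\omega(x).$$
By Taylor's formula there is a small $\kappa>0$ with the following property. In exponential charts, for $|z|\le\kappa\,\omega(x)^{-3}$, the map $c(a,y)$ differs from its linear part by at most $\varepsilon|z|_x$ in the norm $|\cdot|_{ax}$.

Choose $\omega_0$ so that $X_0=\{\omega\le\omega_0\}$ has measure greater than $1-p$. Then $B'=B\cap X_0$ has measure greater than $p$.

**Step 2: a partition, following Mañé [Mañ].** Let $\tau$ be the first return time to $X_0$. On $X_0$ put
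$$\rho(x)=\kappa\,\omega_0^{-3}\exp\Big(-\sum_{0\le j<\tau(x)}\big(3\varepsilon+F^1_a(a^jy)\big)\Big).$$
By Kac's formula $\log\rho$ is integrable. Divide each set $\{e^{-l}\le\rho<e^{1-l}\}$ into $O(e^{dl})$ pieces whose projections to $M$ have diameter at most $e^{-l}$. Together with $X\setminus X_0$, these form a countable partition $\mathcal P$. It has finite entropy because the level $l$ has finite mean. Let $\mathcal P^N=\bigvee_{0\le j<N}a^{-j}\mathcal P$.

Take a partition of $M$ into $O(e^{4\varepsilon dN})$ sets of diameter at most $e^{-4\varepsilon N}$. Let $\mathcal Q$ be the refinement of $\mathcal P^N$ that also records the cells containing $w_0$ and $w_N$, and whether $x\in B'$.

Suppose that $x\in B'$ and $x'=(x_\beta(s)y,w')$ lie in the same atom of $\mathcal Q$, with $s\in\varpi^{n_0}\mathcal O$. We claim that for large $N$,
$$\operatorname{dist}(w_j,w_j')\le e^{-\varepsilon N}\qquad(0\le j\le N).\tag{2}$$
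By (1), the two fibre orbits follow the same maps. Let $z_j=\exp_{w_j}^{-1}w_j'$ and $Z_j=|z_j|_{a^jx}$. The definition of $\rho$, applied at the last visit to $X_0$, gives $|z_j|\le\kappa\,\omega(a^jx)^{-3}$ for $j<N$. So, in the Lyapunov norms,
$$|z^u_{j+1}|\ge e^{9\varepsilon}|z^u_j|-\varepsilon Z_j,\qquad|z^{cs}_{j+1}|\le e^{2\varepsilon}Z_j .$$
If $Z_j=|z^u_j|$, then $Z_{j+1}=|z^u_{j+1}|\ge Z_j$, and inductively $Z_j\le Z_N$. Before the first such index, $Z_j\le e^{2\varepsilon j}Z_0$. Hence
$$|z_j|\le\max(e^{2\varepsilon N}Z_0,Z_N)\le\omega_0e^{-2\varepsilon N},$$
which proves (2).

**Step 3: entropy.** The action of $x_\beta(\varpi^{n_0}\mathcal O)$ on $Y$ is free. So $Y\cong\varpi^{n_0}\mathcal O\times Y_1$, and $m$ is a product with Haar measure on the first factor. For $n\geq n_0$, let $\mathcal Y_n$ be the $\sigma$-algebra generated by the second coordinate and by the first coordinate modulo $\varpi^n$. Let $D_n$ be the $\varpi^n$-digit of the first coordinate. Pull these back to $X$, and write $\mathsf H$ for entropy with respect to $\mu$.

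Then $\mathcal Y_{n+1}=\mathcal Y_n\vee D_n$ and $\mathsf H(D_n|\mathcal Y_n)=\log q$. Also $a\mathcal Y_n\supset\mathcal Y_n$, and $\mathcal Y_n$ increases to the $\sigma$-algebra $\mathcal Y$ of $Y$.

For each $R$, subadditivity and $a\mathcal Y_N\supset\mathcal Y_N$ give
$$\mathsf H(\mathcal P^N|\mathcal Y_N)\le\lceil N/R\rceil\,\mathsf H(\mathcal P^R|\mathcal Y_N).$$
By martingale convergence,
$$\limsup_N\tfrac1N\mathsf H(\mathcal P^N|\mathcal Y_N)\le\inf_R\tfrac1R\mathsf H(\mathcal P^R|\mathcal Y).$$
Therefore $\mathsf H(\mathcal P^N|\mathcal Y_N)-\mathsf H(\mathcal P^N|\mathcal Y)=o(N)$. The chain rule now gives
$$\sum_{n=N}^{2N}\big(\log q-\mathsf H(D_n|\mathcal Y_n\vee\mathcal Q)\big)\le\mathsf H(\mathcal Q|\mathcal Y_N)-\mathsf H(\mathcal Q|\mathcal Y)\le8\varepsilon dN+o(N).$$
The summands are nonnegative, and at least $N/2$ indices have the required parity. So for large $N$, one of these indices $n$ satisfies
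$$\mathsf H(D_n|\mathcal Y_n\vee\mathcal Q)\ge(1-p/2)\log q.\tag{3}$$

Take $\theta=\varepsilon$, and suppose $B\setminus E$ contains no pair as required. By (2), $D_n$ is constant on each atom of $\mathcal Y_n\vee\mathcal Q\vee\{E,E^c\}$ contained in $B'\setminus E$. Hence
$$\mathsf H(D_n|\mathcal Y_n\vee\mathcal Q)\le\mathsf H(\{E,E^c\})+(1-p+\mu(E))\log q .$$
This contradicts (3) when $\mu(E)$ is less than a constant $\eta=\eta(p,q)>0$. ∎

## 5. Slow roots

Let $\mu\in\mathcal M$ be $A_0$-invariant. Call a root $\chi$ **slow** for $\mu$ if $\mu$ is $U_\chi$-invariant and, for every $r$,
$$I^r_\mu(x_\chi(t))=o(\log|t|)\qquad\text{as }|t|\to\infty .$$

**Lemma 7.** *Suppose $\mu$ is $A_0U_\chi$-invariant. Then $\chi$ is slow in each of the following cases.*

*(i) Some $b\in A_0$ has $\chi(b)\ne1$ and $\lambda_\mu(b)=0$.*

*(ii) Some $b\in A_0$ has $\chi(b)=1$, and every $b$-invariant function in $L^2(\mu)$ is $U_\chi$-invariant.*

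*Proof.* (i) Write $x_\chi(t)=b^nu_0b^{-n}$ with $u_0\in K\cap U_\chi$ and $|n|\asymp\log|t|$. By Lemma 5(a), $I^r_\mu(x_\chi(t))\le2I^r_\mu(b^n)=o(|n|)$.

(ii) Put $U=U_\chi$. Fix $r$, and fix $a\in A_0$ with $|\chi(a)|<1$. Using measurable orthonormal frames, write the cocycle on $J^r$ as a matrix cocycle $J(g,x)$. Let $\Lambda(x)$ be the matrix acting on each Oseledets space of $a$ by its exponent. For $u\in U$ define
$$\Phi_x(u)=J(u,x)^{-1}\Lambda(ux)J(u,x).$$
The cocycle identity gives
$$\Phi_x(uv)=J(v,x)^{-1}\Phi_{vx}(u)J(v,x)\qquad(u,v\in U).\tag{4}$$
The Oseledets splitting of $a$ is $A_0$-equivariant. So for each $g\in A_0$ and almost every $(x,u)$,
$$\Phi_{gx}(gug^{-1})=J(g,x)\Phi_x(u)J(g,x)^{-1}.\tag{5}$$

Let $L^0(U)$ be the space of measurable real functions modulo null sets, with a bounded metric for local convergence in measure. Let $W_x\subset L^0(U)$ be the span of the entries of $\Phi_x$. It is finite-dimensional, hence closed. By (5), $W_{bx}=W_x$. By (4), $W_{vx}$ is the translate of $W_x$ by $v$.

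For $\phi$ in a countable dense subset of $L^0(U)$, the function $x\mapsto\operatorname{dist}(\phi,W_x)$ is measurable and $b$-invariant, hence $U$-invariant. These functions determine $W_x$. So almost every $W_x$ is invariant under a countable dense set of translations, and by continuity under all translations.

A continuous finite-dimensional real representation of the totally disconnected group $U$ has open kernel. Therefore
$$R(x)=\sup\{R:\Phi_x\text{ is invariant under translation by all }x_\chi(t)\text{ with }|t|\le R\}$$
is positive almost everywhere. By (5), $R(ax)=|\chi(a)|R(x)$. Since $a$ preserves $\mu$, this forces $R=\infty$ almost everywhere.

Thus for each $v$ we have $\Phi_x(vu)=\Phi_x(u)$ for almost every $(x,u)$. By (4) this says $\Phi_{ux}(v)=\Lambda(ux)$, so $\Phi_x(v)=\Lambda(x)$ almost everywhere. That is, *$U$ preserves the Oseledets splitting of $a$, together with its exponents.*

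Let $u=x_\chi(t)$, and choose $n\asymp\log|t|$ with $u_0=a^nua^{-n}\in K$. Then
$$J(a^n,ux)J(u,x)=J(u_0,a^nx)J(a^n,x),$$
and $J(u_0,\cdot)$ is an isometry. Given $\varepsilon>0$, let $X_n$ be the set where the Oseledets projections have norm at most $e^{\varepsilon n}$, and where $J(a^n,x)$ scales all vectors in each Oseledets space of exponent $\lambda$ by factors between $e^{n(\lambda-\varepsilon)}$ and $e^{n(\lambda+\varepsilon)}$. Then $\mu(X_n)\to1$. If $x,ux\in X_n$, then $\ell_r(u,x)\le3\varepsilon n+O(1)$.

So $\ell_r(u,\cdot)/n\to0$ in measure as $|t|\to\infty$. This family is uniformly integrable, being dominated by the sum of the Birkhoff averages of $F^r_a$ at $y$ and at $uy$. Hence it tends to $0$ in $L^1$. ∎

The next lemma converts slow growth of jets into an estimate on distances.

**Lemma 8.** *Let $\chi$ be slow, let $a\in A_0$ satisfy $|\chi(a)|\le q^{-3}$, and let $\theta>0$. For $u=x_\chi(t)$ with $|t|\le q^{2N}$ there are sets $E_N(u)$, with $\sup_u\mu(E_N(u))\to0$ as $N\to\infty$, having the following property. If $(y,w)\notin E_N(u)$ and*
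$$\operatorname{dist}\big(c(a^j,y)w,\,c(a^j,y)w'\big)\le e^{-\theta N}\qquad(0\le j\le N),$$
*then $\operatorname{dist}(c(u,y)w,\,c(u,y)w')\le e^{-\theta N/2}$.*

*Proof.* Put
$$f_j=c(a,a^jy),\qquad g_j=c(a,a^juy),\qquad h_j=c(a^jua^{-j},a^jy).$$
Then $h_{j+1}f_j=g_jh_j$, and $h_N=\mathrm{id}$ for $N\ge n_0$. Let $w_j,w_j'$ be the orbits of $w,w'$ under the maps $f_j$.

Set $Q=1+\|F^1_a\|_1$ and choose $r$ with $r\theta>Q+\theta$. Let $\varepsilon>0$ be small in terms of $r$ and $\theta$. Let $E_N(u)$ be the set where one of the following fails:
$$\sum_{j<N}\ell_1(g_j)\le QN,\qquad\max_{j<N}\{\ell_{r+1}(f_j),\ell_{r+1}(g_j)\}\le\varepsilon N,\qquad\max_{j\le N}\ell_r(h_j,w_j)\le\varepsilon N .$$

By the ergodic theorem, the first two conditions fail with probability $o(1)$. This is uniform in $u$ because $u$ preserves $m$.

For the third, slowness gives $\int\ell_r(h_j,w_j)\,d\mu=o(N)$ uniformly in $j$ and $u$. Also
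$$|\ell_r(h_{j+1},w_{j+1})-\ell_r(h_j,w_j)|\le\ell_r(f_j)+\ell_r(g_j).$$
Cut $[0,N]$ into a large fixed number of nearly equal intervals. By the ergodic theorem, the right side sums to at most $\varepsilon N/2$ over each interval, with probability $1-o(1)$. Markov's inequality at the endpoints then gives the third condition with probability $1-o(1)$.

Now let $(y,w)\notin E_N(u)$. Use exponential charts at $w_j$ and at $p_j=h_j(w_j)$. Let $T_j$ be the Taylor polynomial of order $r$ of $h_j$ in these charts, and put $\hat p_j=T_j(w_j')$.

The maps $g_jT_j$ and $T_{j+1}f_j$ have the same $r$-jet at $w_j$. For large $N$ they are defined on the ball of radius $e^{-\theta N}$. On that ball their derivatives up to order $r+1$ are at most $e^{C_r\varepsilon N}$, where $C_r\geq1$ depends only on $r$. We require $C_r\varepsilon<\theta/4$. Taylor's formula gives
$$\operatorname{dist}(g_j\hat p_j,\hat p_{j+1})\le e^{-r\theta N}.$$
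Since $h_N=\mathrm{id}$, we have $\hat p_N=w'_N=g_{N-1}\cdots g_0h_0(w')$. Each map $(g_j\cdots g_0)^{-1}$ is $e^{QN}$-Lipschitz. Summing the errors gives
$$\operatorname{dist}(h_0(w'),\hat p_0)\le Ne^{(Q-r\theta)N}.$$
Finally, $\operatorname{dist}(\hat p_0,h_0(w))=O(e^{(\varepsilon-\theta)N})$. These two bounds prove the lemma for large $N$. ∎

**Lemma 9.** *If one root is slow for $\mu$, then every root is slow, and $\lambda_\mu=0$ on $A_0$.*

*Proof.* Let $\chi$ be slow. Let $\beta$ be one of the two roots that form a base with $\chi$. The Chevalley relations give
$$x_\chi(t)x_\beta(s)x_\chi(-t)=x_\beta(s)\,x_{\beta+\chi}(\pm ts)\cdot\begin{cases}1&\text{in }\mathrm{SL}_3,\\ x_{2\beta+\chi}(\pm ts^2)&\text{in }\mathrm{Sp}_4,\ \chi\text{ long},\\ x_{\beta+2\chi}(\pm t^2s)&\text{in }\mathrm{Sp}_4,\ \chi\text{ short}.\end{cases}\tag{6}$$
Put $l=2$ in the last case and $l=1$ otherwise, and let $\delta=\beta+l\chi$. If $s\to0$ and $\pm t^ls\to\sigma$, with the sign from (6), then the expression (6) tends to $x_\delta(\sigma)$.

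The two possible roots $\delta$ are the two neighbours of $\chi$ in the circular order of the roots. In particular $U_\delta$ commutes with $U_\chi$. For the first assertion it suffices to show that $\delta$ is slow.

Let $\nu_x$ be the weak-* limit, as $j\to\infty$, of the uniform measures on the orbits $x_\chi(\varpi^{-j}\mathcal O)x$. It exists almost everywhere by reverse martingale convergence, and $\mu=\int\nu_x\,d\mu$. Wherever it exists,
$$\nu_{ux}=\nu_x\quad(u\in U_\chi),\qquad\nu_{vx}=v_*\nu_x\quad(v\in U_\delta\cap K).\tag{7}$$
Let $S_x=\{\sigma\in\varpi^{n_0}\mathcal O:x_\delta(\sigma)_*\nu_x=\nu_x\}$. This is a closed additive subgroup.

**Claim.** *Fix $i\ge n_0$ and a finite nonempty set $T\subset\mathcal O$. For almost every $x$ there is $\sigma$ with $|\sigma|=q^{-i}$ such that $\tau^l\sigma\in S_x$ for all $\tau\in T$.*

This is a closed condition on $\nu_x$, so it is measurable in $x$. Suppose it fails on a set of positive measure. By Lusin's theorem, that set contains a compact set $B$ of positive measure on which $x\mapsto\nu_x$ is defined and continuous.

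Choose $a\in A_0$ with $|\beta(a)|<1$ and $|\chi(a)|\le q^{-3}$. Let $\theta$, $\eta$ and $n=n(N)$ be given by Lemma 6. Choose a compact set $C$ on which $x\mapsto\nu_x$ is defined and continuous, with $\mu(X\setminus C)<\eta/(2|T|)$. Put
$$t_N=\varpi^{(i-n)/l},\qquad u_{N,\tau}=x_\chi(\tau t_N),\qquad E=\bigcup_{\tau\in T}\Big(E_N(u_{N,\tau})\cup u_{N,\tau}^{-1}(X\setminus C)\Big).$$
For large $N$ we have $\mu(E)<\eta$. So Lemma 6 gives points $x_N=(y_N,w^{(N)})$ and $x_N'=(x_\beta(s_N)y_N,w'^{(N)})$ in $B\setminus E$.

Pass to a subsequence along which $x_N$ and $x_N'$ converge to a common point $x\in B$, $\pm t_N^ls_N\to\sigma$, and $u_{N,\tau}x_N\to z_\tau\in C$ for each $\tau$. Note that $|\sigma|=q^{-i}$.

Put $x_N''=(y_N,w'^{(N)})$, so that $x_N'=x_\beta(s_N)x_N''$. By (1) and Lemma 8, $u_{N,\tau}x_N''\to z_\tau$. By (6) and continuity of the $K$-action,
$$u_{N,\tau}x_N'=\big(u_{N,\tau}x_\beta(s_N)u_{N,\tau}^{-1}\big)u_{N,\tau}x_N''\longrightarrow v_\tau z_\tau\in C,\qquad v_\tau=x_\delta(\tau^l\sigma).$$
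Continuity of $\nu$ on $B$ and on $C$, with the first identity in (7), gives $\nu_{z_\tau}=\nu_x=\nu_{v_\tau z_\tau}$. By the second identity, $v_\tau$ fixes $\nu_x$ for every $\tau\in T$. This contradicts $x\in B$ and proves the claim.

Let $T$ exhaust a countable dense subset of $\mathcal O$. By compactness, for almost every $x$ and each $i\in\{n_0,n_0+1\}$, there is $\sigma_i$ with $|\sigma_i|=q^{-i}$ and $\tau^l\sigma_i\in S_x$ for all $\tau\in\mathcal O$. It follows that $S_x$ contains a fixed open subgroup:

* If $l=1$, it contains $\varpi^{n_0}\mathcal O$.
* If $l=2$ and $\operatorname{char}k\ne2$, it contains $4\varpi^{n_0}\mathcal O$, since $4\tau=(\tau+1)^2-(\tau-1)^2$.
* If $l=2$ and $\operatorname{char}k=2$, every residue class is a square. So the elements $\tau^2\sigma_i$ realize every valuation $\ge n_0$ with every leading coefficient. Successive approximation gives $S_x=\varpi^{n_0}\mathcal O$.

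Thus an open subgroup of $U_\delta$ preserves $\mu$. By (7) it fixes the functions $x\mapsto\nu_x(\phi)$ for $\phi\in C(X)$, and these are dense in the $U_\chi$-invariant part of $L^2(\mu)$. Conjugating by $A_0$, we see that all of $U_\delta$ preserves $\mu$ and fixes every $U_\chi$-invariant function.

Take $b\in A_0\setminus\{1\}$ with $\delta(b)=1$. Then $\chi(b)\ne1$. So $b$-invariant functions are $U_\chi$-invariant, and hence $U_\delta$-invariant. By Lemma 7(ii), $\delta$ is slow.

So every root is slow. For a coroot $\chi^\vee$, the element $\chi^\vee(t)$ equals $x_\chi(t)x_{-\chi}(-t^{-1})x_\chi(t)$ times a fixed element of $\langle U_\chi,U_{-\chi}\rangle$. Hence $I^1_\mu(\chi^\vee(\varpi^{-n}))=o(n)$. The elements $\chi^\vee(\varpi)$ generate $A_0$, so $\lambda_\mu=0$ on $A_0$. ∎

**Proof of Theorem 4.** Suppose some $A_0$-invariant $\mu\in\mathcal M$ has $\lambda_\mu\not\equiv0$ on $A_0$. Then $\lambda_\mu$ cannot vanish on the kernels of two non-proportional roots. So it is not identically zero on $\ker\chi_1$ for some long root $\chi_1$.

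Choose a positive system with highest root $\chi_1$. List its roots $\chi_1,\chi_2,\dots$ by non-increasing height. The groups $N_j=U_{\chi_1}\cdots U_{\chi_j}$ are normal in the Borel subgroup. Put $N_0=\{1\}$.

Suppose the current measure $\mu$ is $A_0N_{j-1}$-invariant, and $\lambda_\mu(b)>0$ for some $b\in\ker\chi_j$. Lemma 5(b), with $T=A_0U_{\chi_j}$, replaces it by an $A_0N_j$-invariant measure that still has $\lambda_\mu(b)>0$. This step is possible for $j=1$. Repeat it as long as possible. There are two outcomes.

* The step fails at some $j\ge2$. Then $\lambda_\mu$ vanishes on $\ker\chi_j$, so $\chi_1$ is slow by Lemma 7(i).
* We reach a measure invariant under all positive root groups. Take $b\ne1$ in $\ker\chi_1$. By Mautner's lemma, $b$-invariant functions are invariant under $U_{\chi_j}$ for all $j\ge2$. By (6), the group these generate contains $U_{\chi_1}$. So $\chi_1$ is slow by Lemma 7(ii).

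In both cases Lemma 9 contradicts $\lambda_\mu\not\equiv0$.

By Lemma 5(b) and (c), $\|F^r_{a^n}\|_1=o(n)$ for all $a\in A_0$. The function $a\mapsto\lim_n\|F^r_{a^n}\|_1/n$ on $A$ is homogeneous, subadditive and Weyl-invariant, and it vanishes on the image of $A_0$. By irreducibility it vanishes identically. Writing $a$ in a basis of $A$ gives $\|F^r_a\|_1=o(\|a\|)$. The decomposition $H=C_0AC_0$ finishes the proof. ∎

## 6. From mean growth to uniform growth

Let $\Gamma<G=H\times L$ and $\alpha$ be as in Theorem 1. Cocompact lattices are finitely generated and undistorted. So in both cases,
$$\ell_r(\alpha(\gamma))\le C_{r,W}(|\gamma_H|+1)\qquad(\gamma\in\Gamma_W).\tag{8}$$
This is the only use of the distortion hypothesis.

It suffices to prove Theorem 1 for a finite-index subgroup. We may also replace $L$ by the closure of the projection of $\Gamma$. So assume that $\Gamma$ is cocompact or torsion-free, and projects densely to $L$. Then $H$ is ergodic on $Y=G/\Gamma$ with its invariant probability measure $m$. A sufficiently small good subgroup $K$ acts freely on $Y$.

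Choose a compact, symmetric, $K$-bi-invariant generating set $\Sigma\supset K$ of $H$, and let $|g|=\min\{n\ge1:g\in\Sigma^n\}$. Let $W_0\subset L$ be an open, relatively compact identity neighbourhood. By density, $G=(H\times W_0)\Gamma$. Define
$$\operatorname{ht}(y)=\min\{n\ge1:y\in(\Sigma^n\times W_0)\Gamma/\Gamma\}.$$
This function is $K$-invariant and bounded on compact sets.

It also has exponential tails (compare Maucourant's argument in [dlS]). Indeed, let $E_n=\{\operatorname{ht}>n\}$, so that $m(E_n)\le m(E_1)<1$. By property (T), there is $\kappa>0$ such that for each $n$ some $s\in\Sigma$ has $m(E_n\setminus sE_n)\ge\kappa\, m(E_n)$. Since $E_{n+1}\subset E_n\cap sE_n$, we get $m(E_{n+1})\le(1-\kappa)m(E_n)$.

Choose a $K$-equivariant Borel section $\sigma:Y\to G$ with $\sigma(y)\in\Sigma^{\operatorname{ht}(y)}\times W_0$. For $z\in G$ and $g\in H$ put
$$f(z)=\sigma(z\Gamma)^{-1}z\in\Gamma,\qquad c(g,z\Gamma)=\alpha\big(f(gz)f(z)^{-1}\big).$$
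The map $f$ takes finitely many values on each compact set. For $y=z\Gamma$, the element $f(gz)f(z)^{-1}=\sigma(gy)^{-1}g\sigma(y)$ has $L$-component in $W_0^{-1}W_0$. Its $H$-component has length at most
$$|g|+\operatorname{ht}(y)+\operatorname{ht}(gy).\tag{9}$$
By (8), $F^r_g\in L^2(Y)$. The cocycle $c$ is trivial on $K$, so Theorem 4 applies. Note that $F_g^r$ is invariant under $K\cap g^{-1}Kg$.

Let $\pi$ be the unitary representation of $H$ on $L^2(Y)$. Write $P_C$ for averaging over a compact subgroup $C$.

**Lemma 10.** *Let $K'$ be good, let $P=P_{K'}$, and let $b\in A\setminus\{1\}$.*

*(a) If $\psi$ is $(K')^+_b$-invariant, then $P\psi=P_{(K')^-_b}\psi$, and $P\pi(b^j)\psi=P\pi(b^j)P\psi$ for $j\ge0$.*

*(b) On functions of mean zero, the norm of $P\pi(b^j)P$ decays exponentially in $j$.*

*Proof.* Part (a) follows from $P=P_{(K')_b^-}P_{(K')_b^+}$ and $b^j(K')_b^-b^{-j}\subset K'$.

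For any $\psi$, the function $\pi(b^j)P\psi$ is $(K')_b^+$-invariant. So (a) gives $P\pi(b^j)P=(P\pi(b)P)^j$. If (b) fails, all these powers have norm $1$ on functions of mean zero. Then there are $K'$-invariant unit vectors $\xi_j,\xi_j'$ of mean zero with $\|\xi_j-\pi(b^j)\xi'_j\|\to0$.

The groups $b^j(K')_b^+b^{-j}$ increase to $V_b$. So the $\xi_j$ are asymptotically invariant under each element of $\langle K',V_b\rangle$, which equals $H$ by (H2). This is uniform on compact sets because the $\xi_j$ are $K'$-invariant. It contradicts property (T) and ergodicity. ∎

**Proposition 11.** *For every $r$ and every compact $W\subset L$, we have $\ell_r(\alpha(\gamma))=o(|\gamma_H|)$ as $\gamma\to\infty$ in $\Gamma_W$.*

*Proof.* Write $F_g=F^r_g$. All constants below are independent of $\gamma$.

Write $\gamma_H=c_1hc_2$ with $c_1,c_2\in C_0$ and $h\in A$. Put $n=\|h\|$ and $\Omega=K\cap h^{-1}Kh$. Let $\phi$ be the density of the image in $Y$ of normalized Haar measure on $\Omega c_2\times W_0$. It is $\Omega$-invariant, and $\|\phi\|_\infty\le C[K:\Omega]\le Ce^{Cn}$.

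For $u\in\Omega$ and $v\in W_0$,
$$h\cdot(uc_2,v)=(huh^{-1}c_1^{-1},\,v\gamma_L^{-1})\,\gamma .$$
Both $(uc_2,v)$ and the first factor on the right lie in fixed compact sets. This has two consequences:
$$\|P_K\phi\|_\infty,\ \|P_K\pi(h)\phi\|_\infty\le C,\qquad\ell_r(\alpha(\gamma))\le\langle\phi,F_h\rangle+C .$$
By the cocycle identity, $D(a,a')=\langle\pi(a)\phi,F_{a'a^{-1}}\rangle$ is a pseudometric on $A$. We must show that $D(1,h)=o(n)$. To do so we join $1$ to $h$ by a detour far out in $A$.

**Claim.** *There is $C_3$ with the following property. If $F\in L^2(Y)$ is invariant under some open subgroup of $H$, then $\langle\pi(a)\phi,F\rangle\to\int F\,dm$ as $n\to\infty$, uniformly over $\|a\|\ge C_3n$.*

Choose a nontrivial element of $A$ on each edge of each Weyl chamber. Given $a$, write it as a nonnegative combination of the chosen elements of a closed chamber containing it. Let $b$ be the one with the largest coefficient. Then $\log|\chi(a)|\ge\|a\|/C$ for all roots $\chi$ of $V_b$. Since $\phi$ is $\Omega$-invariant, (H3) gives a constant $C_1$ such that, for $j\geq0$,
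$$\|a\|\ge C_1(n+j)\quad\Longrightarrow\quad\pi(b^{-j}a)\phi\text{ is }K_b^+\text{-invariant}.\tag{10}$$
In that case Lemma 10(a) gives, for every good $K'\subset K$,
$$P_{K'}\pi(a)\phi-1=P_{K'}\pi(b^j)P_{K'}\big(\pi(b^{-j}a)\phi-1\big).\tag{11}$$

First take $K'=K$ and $j$ a large fixed multiple of $\lceil n\rceil$. Lemma 10(b) and $\|\phi\|_2\le Ce^{Cn}$ give a constant $C_2$ such that $\|P_K\pi(a)\phi\|_2\le2$ whenever $\|a\|\ge C_2n$.

Next take $j=\lceil n\rceil$. Choose $C_3$ so that $\|a\|\ge C_3n$ implies both the hypothesis of (10) and $\|b^{-j}a\|\ge C_2n$. For $\psi\ge0$ we have $P_{K'}\psi\le[K:K']P_K\psi$. Hence $\|P_{K'}\pi(b^{-j}a)\phi\|_2\le2[K:K']$. For each fixed $K'$, Lemma 10(b) now shows that (11) tends to $0$ in $L^2$. This proves the claim, with $C_3$ independent of $K'$.

Fix an integer $R\ge C_3+1$. The function $\pi(h)\phi$ is $K_h^+$-invariant, and $F_{h^R}$ is $K_h^-$-invariant. By Lemma 10(a) and Theorem 4,
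$$D(h,h^{R+1})=\langle P_K\pi(h)\phi,F_{h^R}\rangle\le C\|F_{h^R}\|_1=o(n).$$
Likewise $\phi$ is $K^+_{h^{-1}}$-invariant, so $D(1,h^{-R})=o(n)$.

Since $\dim(A\otimes\mathbb R)\ge2$, the points $h^{-R}$ and $h^{R+1}$ are joined by a path of length at most $C_4n$ outside the open ball of radius $Rn$. Fix a large number $\rho$. For large $n$, approximate this path by a chain in $A$ with at most $3C_4n/\rho$ steps, each of norm at most $\rho$, that stays outside the ball of radius $C_3n$. Apply the claim to the finitely many functions $F_g$ with $g\in A$ and $\|g\|\le\rho$. This gives
$$\limsup_{n\to\infty}\frac{D(1,h)}n\le\frac{3C_4}\rho\max_{\|g\|\le\rho}\|F_g\|_1 .$$
By Theorem 4, the right side tends to $0$ as $\rho\to\infty$. ∎

## 7. Proof of Theorem 1

By Proposition 11 and (9), for every $\varepsilon>0$,
$$F^r_g(y)\le\varepsilon\big(|g|+\operatorname{ht}(y)+\operatorname{ht}(gy)\big)+C_{r,\varepsilon}.$$
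Since $\operatorname{ht}$ has exponential tails, for all $r$ and all $p,\varepsilon>0$,
$$\int e^{pF^r_g}\,dm\le C_{p,r,\varepsilon}\,e^{\varepsilon|g|}.\tag{12}$$

For an integer $s>d/2$, let $\mathcal H_s$ be the Sobolev space of order $s$ of symmetric $2$-tensors on $M$. A diffeomorphism $\varphi$ acts on it with norm at most $C_se^{C_s\ell_{s+1}(\varphi)}$. Let $H$ act on measurable maps $\xi:Y\to\mathcal H_s$ by
$$(g\xi)(gy)=c(g,y)_*\xi(y).$$
By (12) and Hölder's inequality, this action defines operators
$$L^4(Y;\mathcal H_s)\to L^2(Y;\mathcal H_s)\to L^1(Y;\mathcal H_s)$$
of norm $O(e^{s_0|g|})$. They depend strongly continuously on $g$, because $K$ acts by translation on $Y$ alone.

Apply (H4) to the constant map $\xi_0=\mathsf g$. The averages $\xi_n=\int g\xi_0\,d\zeta_n(g)$ converge in $L^1(Y;\mathcal H_s)$, at rate $O_s(e^{-t_0n})$, to an $H$-invariant map $\xi$. This holds for every $s$, so $\xi(y)$ is smooth for almost every $y$.

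We check that $\xi(y)$ is positive definite. By Jensen's inequality, $\xi_n(y)\ge Z_n(y)^{-1}\mathsf g$, where
$$Z_n(y)=\int e^{2F^1_{g^{-1}}(y)}\,d\zeta_n(g).$$
By (12), $\int Z_n\,dm=O(e^{t_0n/4})$. By Markov's inequality and the Borel–Cantelli lemma, for almost every $y$ and all large $n$,
$$Z_n(y)\le e^{t_0n/2},\qquad\|\xi_n(y)-\xi(y)\|_{C^0}\le e^{-3t_0n/4}.$$
Hence $\xi(y)$ is a smooth Riemannian metric.

For $z\in G$ put $S(z)=\alpha(f(z))^*\xi(z\Gamma)$. Invariance of $\xi$ gives $S(gz)=S(z)$ almost everywhere, for each $g\in H$. So $S$ descends to a measurable map from $L$ to the Polish space of smooth metrics. Since $f(z\gamma)=f(z)\gamma$, it satisfies
$$S(v\gamma_L)=\alpha(\gamma)^*S(v)\qquad\text{for all }\gamma\in\Gamma\text{ and almost every }v\in L.$$

Let $W\subset L$ be compact. By tightness, there is a compact set $\mathcal C$ of metrics such that $S(v)\in\mathcal C$ for all $v\in W_0\cup W_0W$ outside a set of right Haar measure less than half that of $W_0$. So for each $\gamma\in\Gamma_W$, a positive-measure set of $v\in W_0$ has both $S(v)\in\mathcal C$ and $S(v\gamma_L)\in\mathcal C$.

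Thus each $\alpha(\gamma)$ with $\gamma\in\Gamma_W$ is an isometry between two metrics in $\mathcal C$. The action of $\mathrm{Diff}(M)$ on the space of smooth metrics is proper [Eb], so these diffeomorphisms lie in a compact set. ∎

## 8. Proofs of the corollaries

A compact subgroup of $\mathrm{Diff}(M)$ preserves a smooth metric, by averaging. It is therefore a Lie group.

**Proof of Corollary 2.** The image in $G$ of its simply connected cover is closed and normal, with abelian torsion quotient [Mar, I.2.3]. Since $\Gamma$ is finitely generated, a finite-index subgroup lies in that image. So we may assume $G=H_1\times\dots\times H_l$, with each $H_i$ of the same kind as $H$.

Write $G=D\Gamma$ with $D$ compact and $1\in D$. Given $\gamma=(\gamma_1,\dots,\gamma_l)\in\Gamma$, write
$$(\gamma_1,\dots,\gamma_i,1,\dots,1)=d_i\delta_i,\qquad d_i\in D,\ \delta_i\in\Gamma,$$
with $\delta_0=1$ and $\delta_l=\gamma$. All coordinates of $\delta_i\delta_{i-1}^{-1}$ other than the $i$-th lie in fixed compact sets. Apply Theorem 1 with $H=H_i$ for each $i$. It shows that $\alpha(\Gamma)$ lies in a product of $l$ compact sets. So $\alpha(\Gamma)$ has compact closure and preserves a smooth metric.

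In positive characteristic, every real linear representation of $\Gamma$ has finite image, by arithmeticity and superrigidity [Mar, Chapters VIII–IX], [Ve]. Compact Lie groups are linear, so $\alpha(\Gamma)$ is finite. ∎

**Proof of Corollary 3.** (a) Fix a prime $p\mid N$. Take $H=\mathrm{SL}_n(\mathbb Q_p)$ and $L=\mathrm{SL}_n(\mathbb R)\times L_f$, where $L_f$ is the product of the groups $\mathrm{SL}_n(\mathbb Q_{p'})$ over the other primes $p'\mid N$. The lattice $\Gamma$ is finitely generated, virtually torsion-free and undistorted [LMR]. It is dense in $L$ by strong approximation. By Theorem 1, the map $\overline\Gamma\to L$ is proper and onto. Its kernel $C$ is a compact subgroup of $\mathrm{Diff}(M)$, hence a Lie group.

Let $R$ and $R_f$ be the preimages in $\overline\Gamma$ of $\mathrm{SL}_n(\mathbb R)$ and $L_f$. Then $R$ is a Lie group, and its identity component acts on the compact group $C$ by inner automorphisms. Hence $\operatorname{Lie}R$ is reductive with exactly one noncompact simple ideal. That ideal maps isomorphically onto $\mathfrak{sl}_n(\mathbb R)$.

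Integrating gives a homomorphism $j:\widetilde G\to R$ lifting the covering map. Conjugation by $R_f$ preserves this ideal and acts trivially on $\mathfrak{sl}_n(\mathbb R)$. So $R_f$ centralizes $j(\widetilde G)$. Consequently
$$\kappa_0(\tilde\gamma)=j(\tilde\gamma)^{-1}(\gamma_L,\alpha(\gamma))$$
defines a homomorphism $\widetilde\Gamma\to R_f$.

Project $j$ and $\kappa_0$ to $\mathrm{Diff}(M)$. This gives commuting homomorphisms $\rho$ and $\kappa$ with $\alpha(\gamma)=\rho(\tilde\gamma)\kappa(\tilde\gamma)$. The continuous homomorphism $\rho$ is a smooth action [MZ, Chapter V].

It remains to show that $\kappa$ has finite image. The group $\mathrm{SL}_n(\mathbb Z[1/p])$ is relatively compact in $L_f$. So $\kappa$ maps its preimage in $\widetilde\Gamma$ into a compact Lie group. Let $\tilde u(t)$ be the one-parameter subgroup lifting the elementary matrices $E_{12}(t)$. A lift of $\operatorname{diag}(p,p^{-1},1,\dots,1)$ conjugates $\tilde u(1)$ to $\tilde u(1)^{p^2}$.

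In a faithful unitary representation of that compact group, the eigenvalues of $\kappa(\tilde u(1))$ are therefore roots of unity. So this element has finite order, and $\ker\kappa$ is infinite. By the normal subgroup theorem [Mar], $\ker\kappa$ has finite index.

(b) Apply (a) for each even $N$, obtaining $\rho_N$ and $\kappa_N$. The actions $\rho_N$ and $\rho_2$ agree on a finite-index subgroup of the preimage of $\mathrm{SL}_n(\mathbb Z[1/2])$. That subgroup is dense in $\widetilde G$, so $\rho_N=\rho_2=:\rho$.

The $\kappa_N$ therefore combine into a homomorphism $\kappa$ with torsion image, defined on the preimage $\Delta$ of $\mathrm{SL}_n(\mathbb Q)$. Its kernel projects to a noncentral normal subgroup of $\mathrm{SL}_n(\mathbb Q)$, hence onto $\mathrm{SL}_n(\mathbb Q)$. So $\kappa(\Delta)$ is generated by $\kappa(z)$, where $z$ generates the kernel of $\widetilde G\to\mathrm{SL}_n(\mathbb R)$.

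The element $z$ is the commutator of lifts of $\operatorname{diag}(-1,-1,1,\dots,1)$ and $\operatorname{diag}(1,-1,-1,1,\dots,1)$, as one sees in $\mathrm{Spin}(3)$. Since $\kappa(\Delta)$ is abelian, $\kappa(z)=\mathrm{id}$, and so $\kappa$ is trivial. Then $\rho(z)=\alpha(1)=\mathrm{id}$. So $\rho$ descends to $\mathrm{SL}_n(\mathbb R)$ and extends $\alpha$. ∎
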